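\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A_{\inf}}
\newcommand{\calO}{\mathcal O}
\newcommand{\calH}{\mathcal H}
\newcommand{\calD}{\mathcal D}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calK}{\mathcal K}
\newcommand{\calT}{\mathcal T}
\newcommand{\calV}{\mathcal V}
\newcommand{\frakX}{\mathfrak X}
\newcommand{\frakU}{\mathfrak U}
\newcommand{\frakT}{\mathfrak T}
\newcommand{\frakm}{\mathfrak m}
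\newcommand{\Op}{\widehat{\mathcal O}^+}
\newcommand{\et}{{\mathrm{\acute et}}}
\newcommand{\proet}{{\mathrm{pro\acute et}}}
\newcommand{\rH}{\mathrm H}
\newcommand{\rR}{\mathrm R}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}

\begin{document}
\title{On the integral Hodge--Tate decomposition with arbitrary reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a $p$-adic field and let $X$ be a flat proper formal $\calO_K$-scheme with smooth generic fiber. Nothing is assumed about the special fiber, the ramification of $K$ or the size of $p$. We prove that the Hodge--Tate decomposition holds integrally for $X$, torsion included, up to an explicit error. The error depends only on the cohomological degree and on one number $\delta$, read off from the Jacobian ideal of $X$ and the different of $K$. It is linear in $\delta$, and this order of growth is optimal.

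As applications, we show that Hodge--de Rham degeneration and Kodaira--Akizuki--Nakano vanishing hold on $X$ up to errors of the same kind. This gives a form of the Deligne--Illusie theorem, with explicit denominators, for every flat projective $\bZ$-scheme with smooth generic fiber.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $K$ be a $p$-adic field with completed algebraic closure $C$. For a smooth proper variety over $K$, the Hodge--Tate decomposition (\cite{Fon}, \cite{Fal}, \cite{Sch-a}) identifies \'etale cohomology with twisted Hodge cohomology after extending scalars to $C$. Once a model over $\calO_K$ is chosen, both sides carry lattices and torsion, and one wants to know how far apart these are. The precise results of integral $p$-adic Hodge theory need a smooth model (\cite{BMS}, \cite{Min}, \cite{Li}, \cite{GL}) or a semistable one (\cite{CK}). The coherent counterpart, the theorem of Deligne and Illusie \cite{DI}, needs in addition an unramified base and dimension at most $p$. Petrov \cite{Pet} showed that it fails in dimension $p+1$.

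Our starting point is the work of Min and Wang \cite{MW}, who described Hodge--Tate crystals over $\calO_K$ as pairs $(M,\phi_M)$; see also Bhatt--Lurie \cite{BL}. They conjectured that the Sen operator is $-\phi_M/E'(\pi)$, where $E$ is the minimal polynomial of a uniformizer $\pi$, and this was proved by Gao (see \cite{GMW}, and also \cite{AHLB}). So for good reduction, the Sen operator on Hodge--Tate cohomology has the single denominator $E'(\pi)$. For a singular model, Hodge--Tate cohomology is in general not a perfect complex, and this description gives no direct control.

Now $E'(\pi)$ generates the Jacobian ideal of $\calO_K$ over the Witt vectors of its residue field. The aim of this paper is to show that the Jacobian ideal plays the same role in every dimension and for arbitrary singularities: it alone bounds the failure of the integral Hodge--Tate decomposition, of Hodge--de Rham degeneration and of Kodaira vanishing. The proofs work on the given model, without alterations or extensions of $K$ that add ramification.

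\subsection{Main results}
Unexplained notation can be found in Subsection \ref{notation}. The valuation $v$ is normalized by $v(p)=1$.

\subsubsection{Fundamental results on the Jacobian ideal}
\begin{dfn}\label{Dfn-model}
A {\bf model of dimension $d$} is a flat, separated $p$-adic formal $\calO_K$-scheme $X$ of finite type whose generic fiber is smooth of pure dimension $d$. Its {\bf Jacobian ideal} is $J_X=\Fitt_d(\Omega^1_X)$. It contains a power of $\pi$; let $a_X$ be the least such power. We put
\[\delta=v(a_XE'(\pi)),\qquad c_n=\frac{(n+1)(n+4)}{2}\,\delta+\frac{n(n+1)}{p-1}\quad(n\geq-1).\]
An $\calO_C$-module is {\bf $c$-null} if it is killed by all elements of valuation $>c$. A finite $\calO_K$-module $M$ is $c$-null if $M\otimes_{\calO_K}\calO_C$ is; this means that $\pi^{\lfloor ec\rfloor}M=0$, where $e$ is the ramification index of $K$.
\end{dfn}

A model need not be normal or Cohen--Macaulay, and its special fiber need not be reduced. Let $\frakX=X\widehat\otimes_{\calO_K}\calO_C$, let $Y$ be the generic fiber of $\frakX$, and let $\nu:Y_\proet\to\frakX_\et$ be the natural map. Everything rests on the following local statement.

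\begin{thm}[Theorem \ref{Thm-local}]\label{Intro-local}
For every model $X$ and every $i\geq0$, the natural map
\[\kappa_i:\Omega^i_\frakX\{-i\}\to\rR^i\nu_*\Op\]
has kernel killed by $J_X$ and cokernel killed by $\frakm(\zeta_p-1)^iJ_X$.
\end{thm}

Only the first power of $J_X$ occurs. This matters, because we treat the generators of $J_X$ one at a time and their number is not bounded. The next result splits the complex $\rR\nu_*\Op$.

\begin{thm}[Theorem \ref{Thm-split}]\label{Intro-split}
For every model $X$ there is a canonical morphism
\[h:\bigoplus_{i\geq0}\Omega^i_\frakX\{-i\}[-i]\to\rR\nu_*\Op\]
whose cone $Q$ lies in degrees $\geq0$, such that $\calH^i(Q)$ is $\bigl((i+2)\delta+\frac{2i}{p-1}\bigr)$-null for all $i\geq 0$.
\end{thm}

\subsubsection{Semi-linear $\calO_C$-representations}
For proper $X$ we obtain our main theorem.

\begin{thm}[Theorem \ref{Thm-HT}, Corollary \ref{Cor-torsion}]\label{Intro-HT}
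Let $X$ be a proper model. For every $n\geq 0$ there are $G_K$-equivariant maps
\[\bigoplus_{i+j=n}\rH^j(X,\Omega^i_X)\otimes_{\calO_K}\calO_C\{-i\}\xrightarrow{\ h^n\ }\rH^n(Y,\Op)\longleftarrow\rH^n_\et(Y,\bZ_p)\otimes_{\bZ_p}\calO_C,\]
where the second is an almost isomorphism, the kernel of $h^n$ is $c_{n-1}$-null, and the cokernel of $h^n$ is $c_n$-null. In particular:
\begin{enumerate}
\item The valuations of the elementary divisors of $\rH^n_\et(Y,\bZ_p)$ and of $\bigoplus_{i+j=n}\rH^j(X,\Omega^i_X)$, listed in decreasing order, differ term by term by at most $c_n$.
\item The Sen operator and the projectors of the Hodge--Tate decomposition preserve the \'etale lattice in $\rH^n_\et(Y,\bZ_p)\otimes C$ after multiplication by any scalar of valuation $>c_n$.
\end{enumerate}
\end{thm}

\begin{rmk}
For one fixed $X$, the existence of some bound follows from the rational theory and finite generation. The point is that the bound does not depend on the Betti numbers, the degree or the embedding dimension of $X$. For instance, it is the same for all finite \'etale covers of $X$. If $X$ is smooth or semistable then $\pi\in J_X$, so $\delta\leq1+v(e)$ by the usual bound for the different \cite[III, \S6]{Ser}.
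\end{rmk}

\begin{rmk}\label{Rmk-credit}
For smooth $X$, Theorem \ref{Intro-local} is due to Faltings \cite{Fal}; see also \cite[\S8]{BMS}. Uniform torsion bounds were obtained for the pro-\'etale cohomology of semistable models in \cite{BSSW}, and between crystalline and \'etale torsion of smooth models in \cite{GL}. We reduce to the smooth case by a trace argument borrowed from commutative algebra. It underlies the theorem of Lipman and Sathaye \cite{LS}, which is essentially the case $i=0$ of Theorem \ref{Intro-local}, and the uses of Jacobian ideals in \cite{HH} and \cite{IT}. The morphism $h$ is built from a torsor of first-order liftings, following \cite{DI} and \cite{AGT}. A rational decomposition for singular spaces was constructed by Guo \cite{Guo}.
\end{rmk}

\subsubsection{Further applications}
We give two applications whose statements involve coherent cohomology only. The first concerns the Hodge--de Rham spectral sequence.

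\begin{thm}[Theorem \ref{Thm-HdR}]\label{Intro-HdR}
Let $X$ be a proper model. The cokernel of $\rH^{i+j}(X,\Omega_X^{\geq i})\to\rH^j(X,\Omega^i_X)$ is $(j+1)c_{i+j}$-null. Hence so is the image of every differential leaving $E_r^{i,j}$ in the Hodge--de Rham spectral sequence of $X$.
\end{thm}

The second is a vanishing theorem, uniform in the line bundle.

\begin{thm}[Theorem \ref{Thm-KAN}]\label{Intro-KAN}
Let $X$ be a flat projective $\calO_K$-scheme whose generic fiber is smooth of pure dimension $d$, and let $L$ be ample. Then $\rH^j(X,\Omega^i_X\otimes L^{-1})$ is $c_{i+j-1}$-null for $i+j<d$, and $\rH^j(X,\Omega^i_X\otimes L)$ is $c_{i+j-1}$-null for $i+j>d$.
\end{thm}

The same holds if $L$ is the pullback of an ample line bundle along a morphism which is semismall on the generic fiber. The results at all primes combine into one statement. Let $T_m=\prod_pp^{\lfloor m/(p-1)\rfloor}$.

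\begin{cor}[Corollary \ref{Cor-Z}]
Let $X$ be a flat projective $\bZ$-scheme whose generic fiber is smooth of pure dimension $d$, and let $\Delta$ be a positive integer lying in $\Fitt_d(\Omega^1_{X/\bZ})$. For every ample $L$ and $n=i+j<d$, the group $\rH^j(X,\Omega^i_{X/\bZ}\otimes L^{-1})$ is killed by $\Delta^{n(n+3)/2}\,T_{n(n-1)}$.
\end{cor}

\begin{rmk}
Theorem \ref{Intro-KAN} uses Bhatt's almost vanishing theorem \cite[\S11.2]{Bha}. The strategy of passing from that theorem to coherent cohomology through a splitting is also his; see \cite{IY} for further results under splitting hypotheses. What we add is an approximate splitting for every model, with a uniform and explicit error. The link between the Hodge--Tate and Hodge--de Rham degenerations is known in cases with no error term (\cite{Li}, \cite{Wu}), and Section \ref{Sec-HdR} is a quantitative version of it.
\end{rmk}

\begin{rmk}
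Examples \ref{Exam-field} and \ref{Exam-glue} show that linear growth in $\delta$ is necessary in Theorems \ref{Intro-HT}, \ref{Intro-HdR} and \ref{Intro-KAN}. We do not claim that the dependence on $n$ is optimal: for $\delta=0$ and $d<p$, the results of \cite{DI} can be sharper. We also do not obtain a Kawamata--Viehweg theorem for all big and nef line bundles.
\end{rmk}

\subsection{Notations}\label{notation}
The field $K$ is complete and discretely valued of characteristic $0$, with perfect residue field $k$ of characteristic $p$. We fix a uniformizer $\pi$, with minimal polynomial $E$ of degree $e$ over $W(k)$. The maximal ideal of $\calO_C$ is $\frakm$. Choose compatible systems of roots $\epsilon=(1,\zeta_p,\dots)$ and $\pi^\flat$ in $\calO_C^\flat$. Put $A_{\inf}=W(\calO_C^\flat)$, $\mu=[\epsilon]-1$ and $\xi=\mu/\varphi^{-1}(\mu)$. The twist $\calO_C\{1\}$ is $\xi A_{\inf}/\xi^2A_{\inf}$. We trivialize it by $\xi$ unless the Galois action matters.

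An $A_{\inf}$-module, or a sheaf of such, is {\bf $c$-null} if it is killed by $[b]$ for every $b\in\calO_C^\flat$ with $v(b^\sharp)>c$. For $\calO_C$-modules this agrees with Definition \ref{Dfn-model}, and $0$-null means almost zero. Subquotients of $c$-null modules are $c$-null. An extension of a $c$-null module by a $c'$-null module is $(c+c')$-null, since the value group is dense.

We write $\Omega^i_X$ for the exterior powers of the sheaf of continuous differentials over $\calO_K$, and $\Omega^i_\frakX$ for their pullbacks to $\frakX_\et$. On $Y_\proet$ we have the completed sheaf $\Op$ and the sheaf $\bA=W(\widehat\calO^{+\flat})$. The uncompleted sheaf on $Y_\et$ is $\calO^+$. We abbreviate $\calH^i_\frakX=\rR^i\nu_*\Op$.

\subsection{Organizations}
Section \ref{Sec-prelim} contains the facts on Jacobian minors and on the pro-\'etale site that we need. In Section \ref{Sec-HT} we prove the local comparison, construct the splitting, and deduce the main theorem. Section \ref{Sec-HdR} treats the Hodge--de Rham spectral sequence, and Section \ref{Sec-KAN} the vanishing theorem.

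\section{Preliminaries}\label{Sec-prelim}

Let $R=\calO_K\langle x_1,\dots,x_N\rangle/I$ be an affine model of dimension $d$. Its Jacobian ideal is generated by the minors
\begin{equation}\label{Equ-minor}
a=\det\bigl(\partial f_l/\partial x_j\bigr)_{1\leq l\leq N-d,\ j\notin\Sigma},
\end{equation}
where $f_1,\dots,f_{N-d}\in I$ and $\Sigma\subset\{1,\dots,N\}$ has $d$ elements. Put $R_\Sigma=\calO_K\langle x_j:j\in\Sigma\rangle$.

\begin{lem}\label{Lem-chart}
Assume that $k$ is algebraically closed, and let $z$ be a closed point of $\Spf R$. The coordinates can be chosen so that no $x_j$ vanishes at $z$ and $R$ is finite over $R_\Sigma$ for every $\Sigma$.
\end{lem}
\begin{proof}
By flatness, $\Spec(R/\pi)$ has dimension $d$. By Noether normalization, $d$ general linear forms define a finite map on it. So after a general linear change of coordinates, all coordinate projections to $\mathbb A^d_k$ are finite on $\Spec(R/\pi)$. Lift this change to $\calO_K$. Then $R$ is finite over each $R_\Sigma$ by completeness. Finally, add suitable constants to the $x_j$.
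\end{proof}

\begin{lem}\label{Lem-minor}
Let $a$ be a minor as in \eqref{Equ-minor}.
\begin{enumerate}
\item $a\Omega^i_R$ lies in the submodule generated by the forms $\bigwedge_{j\in P}dx_j$ with $P\subset\Sigma$ and $|P|=i$.
\item Assume that $R$ is finite over $R_\Sigma$. There are finitely many $u_l,w_l\in R$ with the following property. If $A$ is an $R_\Sigma$-algebra and $B=R\otimes_{R_\Sigma}A$ is projective over $A$, then
\[as=\sum_lu_l\Tr_{B/A}(w_ls)\qquad\text{for all }s\in B.\]
\item Let $M$ be a $p$-torsion free $R$-module and let $\sigma:I/I^2\to M$ be $R$-linear. There are $t_1,\dots,t_N\in M$ with $a\sigma(f)=\sum_j\frac{\partial f}{\partial x_j}t_j$ for all $f\in I$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\psi$ be the endomorphism of $\bigoplus_jR\,dx_j$ which fixes $dx_j$ for $j\in\Sigma$ and sends the other basis vectors to the $df_l$. Its determinant is $\pm a$. By Laplace expansion, $a$ kills the cokernel of $\bigwedge^i\psi$. The claim follows because the $df_l$ vanish in $\Omega^1_R$.

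(2) Let $\mathfrak I$ be the kernel of the multiplication map $m:R\otimes_{R_\Sigma}R\to R$. We have $a\in\Fitt_0(\Omega^1_{R/R_\Sigma})$, and this ideal equals $m(\Fitt_0(\mathfrak I))$ because Fitting ideals commute with base change. As $\Fitt_0(\mathfrak I)$ kills $\mathfrak I$, there is $\varepsilon=\sum_lu_l\otimes w_l$ with $\mathfrak I\varepsilon=0$ and $m(\varepsilon)=a$.

View $B\otimes_AB$ as a $B$-module through the first factor. Then $\sum_lu_l\Tr(w_ls)$ is the trace of multiplication by $\varepsilon(1\otimes s)$. Since $\mathfrak I\varepsilon=0$, this endomorphism is the composite
\[B\otimes_AB\xrightarrow{\ m\ }B\xrightarrow{\ b\mapsto(bs\otimes1)\varepsilon\ }B\otimes_AB.\]
The composite in the other order is multiplication by $as$ on $B$, and it has the same trace.

(3) The module $(I/I^2)[\frac1p]$ is projective of rank $N-d$, so $\bigwedge^{N-d+1}(I/I^2)$ is killed by a power of $p$. Consider the square matrix whose rows are indexed by $f_1,\dots,f_{N-d},f$ and whose columns are given by the linear maps $\partial/\partial x_j$ $(j\notin\Sigma)$ and $\sigma$. Its determinant is the value of an alternating form on $I/I^2$ with values in $M$, so it is zero. Expanding along the row of $f$ gives the formula, with coefficients $t_j$ independent of $f$.
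\end{proof}

\begin{lem}\label{Lem-basechange}
If $X$ is a proper model and $\calF$ is a coherent sheaf on $X$ with pullback $\calF_\frakX$, then $\rH^j(\frakX_\et,\calF_\frakX)=\rH^j(X,\calF)\otimes_{\calO_K}\calO_C$.
\end{lem}
\begin{proof}
Pullback to $\frakX$ is exact. So we may assume that $\calF$ is either killed by a power of $p$ or $p$-torsion free. The first case is flat base change for schemes. The second follows by taking the derived limit over the sheaves $\calF/p^m$, since $\rR\Gamma(X,\calF)$ is a perfect complex.
\end{proof}

We recall some standard results.

\begin{prop}[{\cite[\S\S3--6]{Sch-a}, \cite[\S5, \S8]{BMS}}]\label{Prop-proet}
Let $Y$ be a smooth quasi-compact separated rigid space over $C$.
\begin{enumerate}
\item The affinoid perfectoid objects $V$ form a basis of $Y_\proet$. For such $V$, the ring $\Op(V)$ is $p$-complete and $p$-torsion free, $\xi$ is a nonzerodivisor in $\bA(V)$, and $\bA(V)/\xi=\Op(V)$.
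\item $\rR\Gamma(Y_\proet,\Op)=\rR\varprojlim_m\rR\Gamma(Y_\et,\calO^+/p^m)$.
\item If $Y$ is proper, then $\rH^n_\et(Y,\bZ_p)\otimes\calO_C\to\rH^n(Y,\Op)$ is an almost isomorphism.
\item Suppose that $Y$ is the generic fiber of $\Spf S$, with $S$ \'etale over $\calO_C\langle x_1^{\pm1},\dots,x_d^{\pm1}\rangle$. The $p$-power roots of the $x_j$ define a $\bZ_p^d$-cover of $Y$. Let $\eta_1,\dots,\eta_d\in\rH^1(Y,\Op)$ come from the standard basis of $\rH^1(\bZ_p^d,\bZ_p)$, and let $\eta_P=\prod_{j\in P}\eta_j$. Then $\eta_j^2=0$, and there is an almost isomorphism
\[\Bigl(\bigoplus_{|P|=i}S\,\eta_P\Bigr)\oplus N^i\to\rH^i(Y,\Op),\]
where the first summand is free, $N^i$ is killed by $\zeta_p-1$, and $N^0=0$.
\end{enumerate}
\end{prop}

Let $\beta$ be the Bockstein operator of the sequence $0\to\Op\xrightarrow{\xi}\bA/\xi^2\to\Op\to0$. It is an $\calO_C$-linear graded derivation of $\rH^*(Y,\Op)$ with $\beta^2=0$. For a section $f$ of $\Op$, the element $\beta(f)$ is the class of the torsor of lifts of $f$ to $\bA/\xi^2$. In the situation of Item 4, the function $x_j$ has the lift $[x_j^\flat]$ on the cover, and $[\epsilon]^t-1\equiv t(\zeta_p-1)\xi$ modulo $\xi^2$. Hence
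\begin{equation}\label{Equ-beta}
\beta(x_j)=(\zeta_p-1)\,x_j\,\eta_j.
\end{equation}

\section{The integral Hodge--Tate decomposition}\label{Sec-HT}

In this section $X$ is a model of dimension $d$.

\subsection{The local comparison}

\begin{lem}\label{Lem-kappa}
There is a unique map of differential graded algebras $\kappa:(\Omega^\bullet_\frakX,d)\to(\calH^\bullet_\frakX,\beta)$ extending $\calO_\frakX\to\nu_*\Op$. It is functorial in $\frakX$. If $\frakX$ is a formal torus, then $\kappa_i$ is injective and its cokernel is killed by $\frakm(\zeta_p-1)^i$.
\end{lem}
\begin{proof}
Let $x_1,\dots,x_N$ be local sections of $\calO_\frakX$ and let $F$ be a restricted power series over $\calO_C$. Lift it to a restricted power series $\widetilde F$ over $A_{\inf}/\xi^2$. Local lifts $\widetilde x_j$ of the $x_j$ give the lift $\widetilde F(\widetilde x)$ of $F(x)$. Adding $\xi t_j$ to $\widetilde x_j$ adds $\xi\sum_j\frac{\partial F}{\partial x_j}t_j$ to this lift. So $\beta(F(x))=\sum_j\frac{\partial F}{\partial x_j}\beta(x_j)$, and $df\mapsto\beta(f)$ defines a linear map $\kappa_1$ on continuous differentials.

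To extend $\kappa_1$ to the exterior algebra we need $\kappa_1(\omega)^2=0$. Classes of degree one anticommute, so we may take $\omega=df$. Locally $f$ or $f+1$ is a unit, so we may assume that $f$ is a unit. By functoriality we may assume that it is the coordinate of a one-dimensional torus, and then $\beta(f)^2=0$ by \eqref{Equ-beta}. The resulting map commutes with the differentials, because $\beta$ is a derivation of square zero.

On a torus, \eqref{Equ-beta} gives $\kappa_i(\bigwedge_{j\in P}d\log x_j)=(\zeta_p-1)^i\eta_P$. The last assertion now follows from Proposition \ref{Prop-proet} (4).
\end{proof}

\begin{thm}\label{Thm-local}
Let $i\geq0$.
\begin{enumerate}
\item The cokernel of $\kappa_i:\Omega^i_\frakX\to\calH^i_\frakX$ is killed by $\frakm(\zeta_p-1)^iJ_X$.
\item If $\omega$ is a local section of $\Omega^i_\frakX$ and $\kappa_i(\omega)$ is killed by a power of $p$, then $J_X\,\omega=0$.
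\end{enumerate}
\end{thm}
\begin{proof}
Replacing $K$ by its completed maximal unramified extension changes neither $\frakX$ nor $J_X\calO_\frakX$. So assume that $k$ is algebraically closed. It suffices to work near a closed point $z$, with coordinates as in Lemma \ref{Lem-chart}, and to treat a single minor $a$ as in \eqref{Equ-minor}. Invert the $x_j$ with $j\in\Sigma$ and extend scalars to $\calO_C$. We get an open neighborhood $\frakU\subset\frakX$ of $z$ and a finite morphism
\[g:\frakU\to\frakT=\Spf\calO_C\langle x_j^{\pm1}:j\in\Sigma\rangle.\]
The functor $g_*$ on \'etale sheaves is exact and faithful, so we may check both assertions after applying it.

We first construct a transfer map. The generic fiber $g_\eta:U\to T$ is a finite morphism between smooth spaces of pure dimension $d$, so it is flat. Let $\Spa(A,A^\circ)$ be an affinoid \'etale over $T$, with preimage $\Spa(B,B^\circ)$. Then $B=R\otimes_{R_\Sigma}A$ is finite projective over $A$. The value of $\Tr_{B/A}(s)$ at a classical point is a sum of values of $s$, so the trace maps $B^\circ$ into $A^\circ$. Thus we have maps of sheaves
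\[g^*:\calO^+_T\to g_{\eta*}\calO^+_U,\qquad\Tr:g_{\eta*}\calO^+_U\to\calO^+_T\]
on $T_\et$. By Lemma \ref{Lem-minor} (2) and the linearity of the trace, they satisfy
\begin{equation}\label{Equ-transfer}
ay=\sum_lu_l\,g^*\Tr(w_ly),\qquad\Tr(b\,g^*y')=\Tr(b)\,y'.
\end{equation}

For a $p$-torsion free sheaf $\calG$ on $T_\et$, let $\Phi^i(\calG)$ be the sheaf on $\frakT_\et$ associated with
\[\frakT'\mapsto\rH^i\bigl(\rR\varprojlim_m\rR\Gamma(T'_\et,\calG/p^m)\bigr),\]
where $T'$ is the generic fiber of $\frakT'$. This is an additive functor of $\calG$. Proposition \ref{Prop-proet} (2) gives $\Phi^i(\calO_T^+)=\calH^i_\frakT$. Since $g_*$ and $g_{\eta*}$ are exact (for the latter see \cite[Proposition 2.6.3]{Hub}), it also gives $\Phi^i(g_{\eta*}\calO^+_U)=g_*\calH^i_\frakU$. Applying $\Phi^i$, we obtain the usual pullback $g^*:\calH^i_\frakT\to g_*\calH^i_\frakU$ and a map $\Tr$ in the opposite direction. The identities \eqref{Equ-transfer} then hold for local sections $y$ of $g_*\calH^i_\frakU$, $y'$ of $\calH^i_\frakT$ and $b$ of $g_*\calO_\frakU$. Here $\Tr(b)$ is a section of $\calO_\frakT$, because it is power-bounded and $\frakT$ is smooth.

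For Item 1, let $y$ be a local section of $g_*\calH^i_\frakU$ and let $t\in\frakm(\zeta_p-1)^i$. By Lemma \ref{Lem-kappa}, locally $t\Tr(w_ly)=\kappa_i(\omega_l)$ for some forms $\omega_l$ on $\frakT$. By \eqref{Equ-transfer},
\[tay=\kappa_i\Bigl(\sum_lu_l\,g^*\omega_l\Bigr).\]

For Item 2, let $\omega$ be a section of $g_*\Omega^i_\frakU$ over an affine $\frakT'$, with preimage $\Spf S$, and suppose that $p^m\kappa_i(\omega)=0$. Let $\omega_P=\bigwedge_{j\in P}d\log x_j$ be the standard basis of $\Omega^i_\frakT$. By Lemma \ref{Lem-minor} (1), we can write $a\omega=\sum_Pb_P\,g^*\omega_P$ with $b_P\in S$. For every $w\in S$, \eqref{Equ-transfer} gives
\[0=\Tr\bigl(p^mwa\,\kappa_i(\omega)\bigr)=\kappa_i\Bigl(p^m\sum_P\Tr(wb_P)\,\omega_P\Bigr).\]
As $\kappa_i$ is injective on $\frakT$, we get $\Tr(wb_P)=0$. In particular all positive powers of $b_P$ have trace zero, so $b_P$ is nilpotent in $S[\frac1p]$. This ring is reduced and contains $S$. Hence $b_P=0$ for all $P$, and $a\omega=0$.
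\end{proof}

\subsection{Splitting the complex $\rR\nu_*\Op$}

Put $\rho=a_XE'(\pi)$, so that $v(\rho)=\delta$. We use the basis of $Y_\proet$ formed by the affinoid perfectoid $V$ lying over some affine open $\Spf R\subset X$. For such $V$ and $0\neq t\in\calO_K$, let
\[B_t(V)=\bA(V)/\xi^2+t^{-1}\xi\,\Op(V)\ \subset\ (\bA(V)/\xi^2)[\tfrac1p].\]
This is a $p$-complete ring, and a square-zero extension of $\Op(V)$ by $t^{-1}\xi\,\Op(V)$. The element
\[\widetilde\pi=[\pi^\flat]-\frac{E([\pi^\flat])}{E'(\pi)}\]
is the unique root of $E$ in $(A_{\inf}/\xi^2)[\frac1p]$ lifting $\pi$. So it is fixed by $G_K$, and it makes $B_{E'(\pi)}(V)\subset B_\rho(V)$ into $\calO_K$-algebras.

Let $\calT(V)$ be the set of $\calO_K$-morphisms $\Spf B_\rho(V)\to X$ extending the natural morphism $\Spf\Op(V)\to X$. Let
\[\calD_i=\mathcal Hom_{\nu^{-1}\calO_\frakX}(\nu^{-1}\Omega^i_\frakX,\Op),\]
so that $\calD_i(V)=\Hom_R(\Omega^i_R,\Op(V))$. An element $D\in\calD_1(V)$ acts on $\calT(V)$ by sending $s:R\to B_\rho(V)$ to $f\mapsto s(f)+\rho^{-1}\xi D(df)$.

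\begin{lem}\label{Lem-torsor}
$\calT$ is a $\calD_1$-torsor. Its class $o\in\rH^1(Y,\calD_1)$ satisfies $\langle o,\omega\rangle=\rho\,\kappa_1(\omega)$ for every local section $\omega$ of $\Omega^1_\frakX$.
\end{lem}
\begin{proof}
Two lifts differ by a derivation, so the action is simply transitive once $\calT(V)$ is nonempty. Write $R=\calO_K\langle x_1,\dots,x_N\rangle/I$ and lift the $x_j$ to elements $\widetilde x_j\in\bA(V)/\xi^2$. For $f\in I$, evaluation in $B_{E'(\pi)}(V)$ gives
\[f(\widetilde x)=E'(\pi)^{-1}\xi\,\sigma(f)\]
for an $R$-linear map $\sigma:I/I^2\to\Op(V)$. The element $a_X$ is an $R$-linear combination of minors. So Lemma \ref{Lem-minor} (3) gives $t_j\in\Op(V)$ with $a_X\sigma(f)=\sum_j\frac{\partial f}{\partial x_j}t_j$ for all $f\in I$. Then the map $x_j\mapsto\widetilde x_j-\rho^{-1}\xi t_j$ kills $I$ and defines an element of $\calT(V)$.

For $f\in R$, the map $s\mapsto s(f)$ identifies $\langle o,df\rangle$ with the class of the torsor of lifts of $f$ to $B_\rho$, where $\Op$ acts through $\rho^{-1}\xi$. This torsor is the pushout, along multiplication by $\rho$, of the torsor of lifts of $f$ to $\bA/\xi^2$. So its class is $\rho\beta(f)$. The forms $df$ generate $\Omega^1_\frakX$, and the formula follows.
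\end{proof}

Consider the multilinear map $\calD_1^{\times i}\to\calD_i$ sending $(D_1,\dots,D_i)$ to the linear form $\omega_1\wedge\dots\wedge\omega_i\mapsto\det(D_l(\omega_m))$. Let $o_i\in\rH^i(Y,\calD_i)$ be the image of the $i$-th cup power of $o$, with $o_0=1$. Through
\[\rH^i(Y,\calD_i)\to\Ext^i_{\nu^{-1}\calO_\frakX}(\nu^{-1}\Omega^i_\frakX,\Op)=\Hom_{D(\calO_\frakX)}(\Omega^i_\frakX[-i],\rR\nu_*\Op),\]
the class $o_i$ defines a morphism $h_i$, which acts on cohomology sheaves by $\omega\mapsto\langle o_i,\omega\rangle$. Put $h=\sum_ih_i$. Only the chosen generator $\xi$ is not canonical in this construction. So $h_i$ is compatible with $G_K$ when its source is twisted by $\{-i\}$.

Since classes of degree one anticommute, Lemma \ref{Lem-torsor} gives
\[\langle o_i,\omega_1\wedge\dots\wedge\omega_i\rangle=\sum_{\tau}\mathrm{sgn}(\tau)\langle o,\omega_{\tau(1)}\rangle\cdots\langle o,\omega_{\tau(i)}\rangle=i!\,\rho^i\,\kappa_1(\omega_1)\cdots\kappa_1(\omega_i).\]
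In other words,
\begin{equation}\label{Equ-h}
\calH^i(h_i)=i!\,\rho^i\,\kappa_i.
\end{equation}

For $m\geq-1$, let $Q_m$ be the cone of the composite
\[\bigoplus_{i>m}\Omega^i_\frakX[-i]\xrightarrow{\ h\ }\rR\nu_*\Op\to\tau^{>m}\rR\nu_*\Op.\]
Thus $Q_{-1}$ is the cone of $h$. The other $Q_m$ are used in Section \ref{Sec-HdR}.

\begin{thm}\label{Thm-split}
The sheaf $\calH^i(Q_m)$ is zero for $i<0$ and is $\bigl((i+2)\delta+\frac{2i}{p-1}\bigr)$-null for $i\geq0$. For every vector bundle $\calV$ on $\frakX$ and $n\geq-1$, the module $\rH^n(\frakX,Q_m\otimes\calV)$ is $c_n$-null.
\end{thm}
\begin{proof}
We have $a_X\in J_X$, $v(a_X)\leq\delta$ and $v(i!)\leq\frac{i}{p-1}$. By \eqref{Equ-h} and Theorem \ref{Thm-local}, the cokernel of $\calH^i(h_i)$ is $\bigl((i+1)\delta+\frac{2i}{p-1}\bigr)$-null and its kernel is $\delta$-null. For $i=0$ the kernel is zero, since $\calO_\frakX$ is $p$-torsion free.

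The sheaf $\calH^i(Q_m)$ is an extension of $\Ker\calH^{i+1}(h_{i+1})$ by $\Coker\calH^i(h_i)$, where a term is omitted if its index is at most $m$. This proves the first assertion. The second follows from the hypercohomology spectral sequence and the identity
\[\sum_{i=0}^n\Bigl((i+2)\delta+\frac{2i}{p-1}\Bigr)=c_n.\qedhere\]
\end{proof}

\subsection{\'Etale cohomology and the Sen operator}

\begin{thm}\label{Thm-HT}
Let $X$ be a proper model and let $\calV$ be a vector bundle on $X$. The $G_K$-equivariant map
\[h^n:\bigoplus_{i+j=n}\rH^j(X,\Omega^i_X\otimes\calV)\otimes_{\calO_K}\calO_C\{-i\}\to\rH^n(Y,\calV\otimes\Op)\]
has $c_{n-1}$-null kernel and $c_n$-null cokernel. For $\calV=\calO_X$, its target is almost isomorphic to $\rH^n_\et(Y,\bZ_p)\otimes\calO_C$.
\end{thm}
\begin{proof}
Tensor $h$ with $\calV$ and take cohomology, using Lemma \ref{Lem-basechange} and the projection formula. The kernel of $h^n$ is a quotient of $\rH^{n-1}(\frakX,Q_{-1}\otimes\calV)$, and its cokernel embeds into $\rH^n(\frakX,Q_{-1}\otimes\calV)$. Now apply Theorem \ref{Thm-split} and Proposition \ref{Prop-proet} (3).
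\end{proof}

Write a finitely presented $\calO_C$-module as $M\cong\bigoplus_{l\geq1}\calO_C/b_l$ with $v(b_1)\geq v(b_2)\geq\cdots$, and put $\lambda_l(M)=v(b_l)\in[0,\infty]$.

\begin{cor}\label{Cor-torsion}
Let $X$ be a proper model. Let $M$ be the source of $h^n$ for $\calV=\calO_X$, and let $N=\rH^n_\et(Y,\bZ_p)\otimes\calO_C$.
\begin{enumerate}
\item For all $l$, we have $\lambda_l(M)\leq\lambda_l(N)+c_{n-1}$ and $\lambda_l(N)\leq\lambda_l(M)+c_n$.
\item Let $\Lambda$ be the image of $N$ in $N[\frac1p]$. Let $\Theta$ be the Sen operator of $N[\frac1p]$, or one of the projectors of its Hodge--Tate decomposition. Then $b\Theta(\Lambda)\subset\Lambda$ whenever $v(b)>c_n$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Let $0\neq t\in\frakm$. The almost isomorphism $N\to\rH^n(Y,\Op)$ has an inverse up to $t^2$. Composing it with $h^n$ gives $f:M\to N$ whose kernel is $(c_{n-1}+2v(t))$-null and whose cokernel is $(c_n+2v(t))$-null. If $b$ kills $\Ker f$, then $bM$ is a subquotient of $N$. If $b$ kills $\Coker f$, then $bN$ is a subquotient of $M$.

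The inequality $\lambda_l(M)\leq v(b')$ means that $b'M$ is generated by $l-1$ elements. Over a valuation ring this property passes to finitely generated subquotients. Both inequalities follow by letting $v(t)$ tend to $0$.

(2) As $\Lambda$ is finite free, any $y\in N[\frac1p]$ with $\frakm y\subset\Lambda$ lies in $\Lambda$. So $\Lambda$ is also the image of $\rH^n(Y,\Op)$. The image $\Lambda'$ of $M$ therefore satisfies $b\Lambda\subset\Lambda'\subset\Lambda$. Since $h^n[\frac1p]$ is an equivariant isomorphism, it gives the Hodge--Tate decomposition. Hence $\Theta(\Lambda')\subset\Lambda'$.
\end{proof}

\begin{rmk}
In the language of \cite{MW}, the lattice $\Lambda'$ comes from the Hodge--Tate crystal over $\calO_K$ attached to the module $\bigoplus_i\rH^{n-i}(X,\Omega^i_X)/\mathrm{torsion}$, with operator $iE'(\pi)$ on the $i$-th summand. So the \'etale lattice of any proper model lies within $c_n$ of a split Hodge--Tate crystal.
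\end{rmk}

\begin{exam}\label{Exam-field}
Let $K=\bQ_p$ and $X=\Spf\calO_L$, where $\calO_L=\bZ_p[x]/(f)$ is the ring of integers of a finite extension. Then $J_X=(f'(x))$ is the different, and $\delta=\lceil v(f'(x))\rceil$ can be arbitrarily large. The map $h^0$ is evaluation at the roots, $\calO_C[x]/(f)\to\prod_{f(\alpha)=0}\calO_C$. By Lagrange interpolation, $b$ times the idempotent of $\alpha$ lies in the image exactly when $f'(\alpha)$ divides $b$. So the annihilator of the cokernel in $\calO_L$ is exactly $J_X$. Thus Theorem \ref{Thm-local} is sharp, and the error in Theorem \ref{Thm-HT} can exceed $\delta-1$.

Moreover, the Hodge--de Rham differential $\calO_L\to\Omega^1_X=\calO_L/J_X$ hits a generator. So it is not killed by $p^m$ for any $0\leq m<\delta$.
\end{exam}

\section{The degeneration of the Hodge--de Rham spectral sequence}\label{Sec-HdR}

In this section $X$ is a proper model. We first work with the complex $(\calH^\bullet_\frakX,\beta)$, using the filtered d\'ecalage as in \cite[\S6]{BMS} and \cite{Wu}, and then return to $\Omega^\bullet_\frakX$ through $\kappa$. All cohomology is taken on $\frakX_\et$ unless a space is indicated.

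Represent $\rR\nu_*\bA$ by a complex $\calK$ of sheaves of $\xi$-torsion free $A_{\inf}$-modules. Then $\overline\calK=\calK/\xi$ represents $\rR\nu_*\Op$. For $m\geq0$, define a subcomplex $F^m\subset\xi^m\calK$ by
\[(F^m)^l=\begin{cases}\xi^m\calK^l,&l<m,\\ \{y\in\xi^l\calK^l:dy\in\xi^{l+1}\calK^{l+1}\},&l\geq m.\end{cases}\]
Then $F^{m+1}\subset F^m$, and division by $\xi^m$ identifies
\[F^m/F^{m+1}=\tau^{\leq m}\overline\calK.\]
Sending $\xi^ly$ to the class of $y$, in degrees $l\geq m$, defines a map of complexes $F^m\to(\calH^{\geq m}_\frakX,\beta)$. These maps are compatible as $m$ varies. On graded pieces they induce the projections $\tau^{\leq m}\overline\calK\to\calH^m_\frakX[-m]$.

\begin{lem}\label{Lem-kernels}
Let $n,m\geq0$.
\begin{enumerate}
\item The kernel of $\rH^{n+1}(\xi^{m+1}\calK)\to\rH^{n+1}(\xi^m\calK)$ is $0$-null.
\item The kernel of $\rH^{n+1}(\tau^{\leq m}\overline\calK)\to\rH^{n+1}(\overline\calK)$ is $c_n$-null.
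\item For $m\leq n+1$, the kernel $N_m$ of $\rH^{n+1}(F^m)\to\rH^{n+1}(\xi^m\calK)$ is $(n+1-m)c_n$-null.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This kernel is the $\xi$-torsion of $\rH^{n+1}(Y,\bA)$, which is the cokernel of $\rH^n(Y,\bA)\to\rH^n(Y,\Op)$. Classes coming from $\rH^n_\et(Y,\bZ_p)$ lift to $\bA$, so Proposition \ref{Prop-proet} (3) applies.

(2) This kernel is the cokernel of $\rH^n(\overline\calK)\to\rH^n(\tau^{>m}\overline\calK)$. By the definition of $Q_m$, it is a subquotient of $\rH^n(Q_m)$. Apply Theorem \ref{Thm-split}.

(3) The complex $\xi^m\calK/F^m$ is zero in degrees $<m$, so $N_{n+1}=0$. We argue by descending induction on $m$. The image of $N_m$ in $\rH^{n+1}(F^m/F^{m+1})$ lies in the kernel of Item 2, so it is $c_n$-null. Let $N'\subset\rH^{n+1}(F^{m+1})$ be the preimage of $N_m$. It surjects onto the kernel of $N_m\to\rH^{n+1}(F^m/F^{m+1})$. It contains $N_{m+1}$, and $N'/N_{m+1}$ embeds into the kernel of Item 1. So $N'$ is $(n-m)c_n$-null, and the claim follows.
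\end{proof}

\begin{thm}\label{Thm-HdR}
Let $n=i+j$. The cokernel of $\rH^n(X,\Omega_X^{\geq i})\to\rH^j(X,\Omega^i_X)$ is $(j+1)c_n$-null. So is the image of every differential $d_r$, $r\geq1$, leaving $E_r^{i,j}$ in the Hodge--de Rham spectral sequence of $X$.
\end{thm}
\begin{proof}
The images of the differentials are subquotients of the cokernel. By Lemma \ref{Lem-basechange}, the base change of the cokernel to $\calO_C$ is the image of the connecting map
\[\partial:\rH^j(\Omega^i_\frakX)\to\rH^{n+1}(\Omega_\frakX^{\geq i+1}).\]
Consider the map $\kappa_*:\rH^{n+1}(\Omega_\frakX^{\geq i+1})\to\rH^{n+1}(\calH_\frakX^{\geq i+1})$. We bound the image of $\kappa_*\partial$ and the kernel of $\kappa_*$ separately.

Let $\omega\in\rH^j(\Omega^i_\frakX)$. The morphism $h_i$ factors through $\tau^{\leq i}\overline\calK$. So by \eqref{Equ-h}, the class $i!\rho^i\kappa_i(\omega)$ lifts to $\rH^n(F^i/F^{i+1})$. Let $y\in\rH^{n+1}(F^{i+1})$ be the boundary of such a lift. Its image in $\rH^{n+1}(\calH_\frakX^{\geq i+1})$ is $i!\rho^i\kappa_*\partial(\omega)$. The class $y$ dies in $\rH^{n+1}(F^i)$, hence in $\rH^{n+1}(\xi^i\calK)$. By Items 1 and 3 of Lemma \ref{Lem-kernels}, the kernel of $\rH^{n+1}(F^{i+1})\to\rH^{n+1}(\xi^i\calK)$ is $jc_n$-null. Therefore the image of $\kappa_*\partial$ is $\bigl(jc_n+i\delta+\frac i{p-1}\bigr)$-null.

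The kernel of $\kappa_*$ is a quotient of $\rH^n$ of the cone of $\Omega_\frakX^{\geq i+1}\to\calH_\frakX^{\geq i+1}$. This module is filtered by subquotients of $\rH^{n+1-l}(\Ker\kappa_l)$ for $i<l\leq n+1$ and of $\rH^{n-l}(\Coker\kappa_l)$ for $i<l\leq n$. By Theorem \ref{Thm-local}, it is $\bigl((2j+1)\delta+\sum_{l=i+1}^n\frac l{p-1}\bigr)$-null.

The sum of the two exponents is at most
\[jc_n+(2n+1)\delta+\frac{n(n+1)}{2(p-1)}\leq(j+1)c_n.\qedhere\]
\end{proof}

\section{Kodaira--Akizuki--Nakano vanishing}\label{Sec-KAN}

In this section $X$ is a flat projective $\calO_K$-scheme whose generic fiber is smooth of pure dimension $d$. We apply the previous results to its $p$-adic completion, which has the same coherent cohomology. We need the following theorem of Bhatt.

\begin{thm}[{\cite[\S11.2]{Bha}; see also \cite[\S2]{LP}}]\label{Thm-Bhatt}
Let $Z$ be a flat projective $\calO_K$-scheme with an ample line bundle $A$. Let $\calF$ be a constructible complex of $\bF_p$-sheaves on $Z_C$ lying in perverse degrees $\geq0$. Then $\rH^n(Z^{\mathrm{ad}}_{C,\et},\calF\otimes A^{-1}\otimes\calO^+/p)$ is almost zero for $n<0$.
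\end{thm}

Let $f:X\to Z$ be a morphism to such a scheme and let $L=f^*A$. Let $Z_s\subset Z_C$ be the locus where the fiber of $f_C$ has dimension $s$, and put
\[r=\max\{\dim Z_s+2s-d:\ s\geq 0,\ Z_s\neq\emptyset\}.\]
Thus $r=0$ exactly when $f_C$ is semismall. For an ample $L$ we can take $f=\mathrm{id}$, and then $r=0$.

\begin{thm}\label{Thm-KAN}
Let $n=i+j$. The following modules are $c_{n-1}$-null:
\begin{enumerate}
\item $\rH^j(X,\Omega^i_X\otimes L^{-1})$ if $n<d-r$, and its torsion submodule if $n=d-r$;
\item $\rH^j(X,\Omega^i_X\otimes L)$ if $n>d+r$.
\end{enumerate}
\end{thm}
\begin{proof}
By proper base change, $\rR f_{C*}\bF_p[d]$ lies in perverse degrees $\leq r$. It is self-dual up to a twist, so it lies in perverse degrees $\geq-r$. For a proper morphism of varieties over $C$, the functor $\calF\mapsto\calF\otimes\calO^+/p$ almost commutes with derived pushforward \cite[Theorem 3.13]{Sch-b}. So Theorem \ref{Thm-Bhatt} shows that $\rH^n(Y,L^{-1}\otimes\calO^+/p)$ is almost zero for $n<d-r$. By Poincar\'e duality for $\calO^+/p$-vector bundles on the smooth proper space $Y$ \cite{Zav}, the module $\rH^n(Y,L\otimes\calO^+/p)$ is almost dual to $\rH^{2d-n}(Y,L^{-1}\otimes\calO^+/p)$. So it is almost zero for $n>d+r$. By d\'evissage, both statements hold modulo every $p^m$.

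We pass to the limit over $m$ by the Milnor sequence. The only term needing comment is $\varprojlim^1M_m$ for $M_m=\rH^{d+r}(Y,L\otimes\calO^+/p^m)$. The transition maps are almost surjective, so those of the system $(\frakm M_m)$ are surjective, and $\varprojlim^1M_m$ is almost zero.

Hence $\rH^n(Y,L^{-1}\otimes\Op)$ is almost zero for $n<d-r$, and $\rH^n(Y,L\otimes\Op)$ is almost zero for $n>d+r$. The $p^m$-torsion of $\rH^{d-r}(Y,L^{-1}\otimes\Op)$ is a quotient of $\rH^{d-r-1}(Y,L^{-1}\otimes\calO^+/p^m)$, so it is almost zero too. The theorem now follows from the bound on $\Ker h^n$ in Theorem \ref{Thm-HT}, applied to $\calV=L^{\mp1}$.
\end{proof}

\begin{cor}\label{Cor-Z}
Let $X$ be a flat projective $\bZ$-scheme whose generic fiber is smooth of pure dimension $d$. Let $\Delta$ be a positive integer lying in $\Fitt_d(\Omega^1_{X/\bZ})$, let $L$ be ample, and let $n=i+j$.
\begin{enumerate}
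\item The integer $\Delta^{n(n+3)/2}\,T_{n(n-1)}$ kills $\rH^j(X,\Omega^i_{X/\bZ}\otimes L^{-1})$ if $n<d$, and kills $\rH^j(X,\Omega^i_{X/\bZ}\otimes L)$ if $n>d$.
\item The integer $\Delta^{(j+1)(n+1)(n+4)/2}\,T_{(j+1)n(n+1)}$ kills every differential leaving position $(i,j)$ in the Hodge--de Rham spectral sequence of $X/\bZ$.
\end{enumerate}
\end{cor}
\begin{proof}
All groups involved are finitely generated, so we may tensor with $\bZ_p$ for each prime $p$. For $K=\bQ_p$ we have $E'(\pi)=1$, so $\delta\leq v(\Delta)$. A finite $\bZ_p$-module is $c$-null exactly when it is killed by $p^{\lfloor c\rfloor}$. Now apply Theorems \ref{Thm-KAN} and \ref{Thm-HdR}.
\end{proof}

\begin{exam}\label{Exam-glue}
Let $d\geq2$ and $m\geq1$. Let $X$ be obtained by gluing two copies of $\bP^d_{\bZ_p}$ along the closed subscheme defined by $(p^m,x_1,\dots,x_d)$ in a standard affine chart. Let $L$ be the pullback of $\calO(1)$ along the finite map $X\to\bP^d_{\bZ_p}$. The exact sequence $0\to\calO_X\to\calO_{\bP^d}^{\oplus2}\to\bZ/p^m\to0$ gives
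\[\rH^1(X,L^{-1})\cong\bZ/p^m.\]
Over the chart, $\calO_X$ is generated by $y_0=(p^m,0)$ and $y_l=(x_l,0)$ for $1\leq l\leq d$. The relations $y_0^2-p^my_0$ and $p^my_l-x_ly_0$ give the minor $(2y_0-p^m)p^{dm}$, and $(2y_0-p^m)^2=p^{2m}$. Away from the glued point $X$ is smooth, so $\delta\leq(d+2)m$. Hence the bound in Theorem \ref{Thm-KAN} must grow linearly with $\delta$.
\end{exam}

\end{document}
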